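\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\od}{^{\mathrm{o}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title[Stability of contracting sphere blow-up]{Blow-up on a contracting sphere for the focusing 3d NLS is radially stable}
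\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that blow-up on a contracting sphere for the 3d cubic NLS $i\partial_t\psi+\Delta\psi+2|\psi|^2\psi=0$ is stable under radial perturbations. There is a set of radial $H^1$ data, open for the scale-invariant norm $\dot H^{1/2}$, whose solutions concentrate in a shell of radius $\sim(T-t)^{1/3}$ and width $\sim(T-t)^{2/3}$. Each of them is an explicit profile plus a remainder that converges in $L^2$. The set contains the solutions constructed by Holmer, Perelman and Roudenko. This confirms, for this equation, the stability observed numerically by Fibich, Gavish and Wang. The proof conjugates the linearized flow to the free one by a Darboux transformation, and then combines one- and three-dimensional Strichartz estimates.
\end{abstract}

\maketitle

\section{Introduction}

We study the focusing cubic Schr\"odinger equation in three space dimensions,
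\begin{equation}\label{E:NLS}
i\partial_t\psi+\Delta\psi+2|\psi|^2\psi=0,\qquad x\in\R^3 .
\end{equation}
Every $\psi_0\in H^1$ generates a unique maximal solution. If its forward time of existence $T$ is finite, then $\|\nabla\psi(t)\|_{L^2}\to\infty$ as $t\to T$; see \cite{Caz}. The flow preserves the mass and the energy,
$$
M(\psi)=\int|\psi|^2\,dx,\qquad E(\psi)=\int\big(|\nabla\psi|^2-|\psi|^4\big)\,dx,
$$
and the scaling $\psi\mapsto\kappa\psi(\kappa x,\kappa^2t)$ preserves the $\dot H^{1/2}$ norm.

Two mechanisms of radial blow-up are known. The first is self-similar. Its profile was constructed by Donninger--Sch\"orkhuber \cite{DS}, and the work of Li \cite{Li} gives stability in finite codimension. In the second, the solution concentrates on a sphere that shrinks to the origin. This was predicted by Degtyarev--Zakharov--Rudakov \cite{DZR} and Holmer--Roudenko \cite{HR07}, and computed by Fibich--Gavish--Wang \cite{FGW}. Such solutions were constructed by Holmer--Perelman--Roudenko \cite{HPR}, for every value of the energy. Independently, Merle--Rapha\"el--Szeftel \cite{MRS} constructed them for a range of dimensions and powers.

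Both constructions integrate the equation away from the singularity, and they produce special solutions whose entire mass collapses. The computations of \cite{FGW} suggest that the mechanism is stable in the radial class. This question is left open in \cite[Remark 3]{HPR}, and it is singled out as an open problem in \cite[\S1]{MRS}. Stability is known for blow-up on a \emph{fixed} sphere for the quintic equation \cite{R,RS}, and on a fixed circle for \eqref{E:NLS} \cite{HR11,Z}. In those cases the reduced problem is mass critical and the log-log theory applies. Here the reduced problem is the subcritical 1d cubic NLS, and that theory is not available.

For $m>0$ and $\tau>0$, set $q_m=(2\sqrt3\,m\tau)^{1/3}$, $\lambda_m=m/q_m^2$, and
\begin{equation}\label{E:S}
S_m(x,\tau)=\lambda_m\,e^{i\lambda_m(3q_m-|x|)/\sqrt3}\,\sech\big(\lambda_m(|x|-q_m)\big).
\end{equation}
The function $\overline{S_1}$ is the profile of \cite{HPR}, where blow-up occurs backward in time.\footnote{The constant $\theta_0$ printed in Theorem 1.1 of the arXiv version of \cite{HPR} is the coefficient of $t^{-4/3}$ in $\theta'$. Integrating $\theta'$ gives the phase in \eqref{E:S}.} We prove the following.

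\begin{theorem}\label{T:main}
There is a nonempty set $\cO\subset H^1_{\rm rad}(\R^3)$, invariant under the flow and open with respect to the $\dot H^{1/2}$ norm (hence open in $H^1_{\rm rad}$), with the following properties.
\begin{enumerate}
\item[(i)] If $\psi_0\in\cO$, then the solution of \eqref{E:NLS} blows up at a finite time $T>0$. There are $m>0$, $\gamma\in\R$ and $\psi^*\in H^{51/100}(\R^3)$ such that
$$
\psi(t)=e^{i\gamma}S_m(T-t)+h(t),
$$
where, as $t\to T$,
\begin{equation}\label{E:h}
\|h(t)-\psi^*\|_{L^2}+(T-t)^{2/3}\|\nabla h(t)\|_{L^2}\to0 .
\end{equation}
\item[(ii)] If $\psi$ is one of the solutions constructed in \cite[Theorem 1.1]{HPR}, then $\overline{\psi(t)}\in\cO$ for every $t$ in its interval of existence.
\item[(iii)] The blow-up time is continuous on $\cO$ with respect to the $\dot H^{1/2}$ norm.
\end{enumerate}
\end{theorem}

\begin{remarks}
1. It follows from (i) that $|\psi(t)|^2\rightharpoonup8\pi m\,\delta_0+|\psi^*|^2$ and that
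$$
\|\nabla\psi(t)\|_{L^2}^2=\big(\tfrac{16\pi}3+o(1)\big)\,m\,\lambda_m(T-t)^2\sim(T-t)^{-4/3}.
$$
Thus the rate in the universal upper bound of \cite{MRS} is attained on an open set of radial data. The critical norm of $\psi(t)$ diverges, but that of $\psi^*$ is finite.

2. The set $\cO$ is explicit. It consists of the trajectories that meet the set $\cB$ in \eqref{E:B}, which is a union of $\dot H^{1/2}$ balls around smooth compactly supported shells. The results of \cite{HPR} are used only for (ii).

3. The norm $\dot H^{1/2}$ in (iii) cannot be replaced by $H^\sigma$ with $0\le\sigma<\frac12$. Take $\psi_0\in\cO$ of finite variance and a radial $f\in C_c^\infty$ with $E(f)<0$. Then $\psi_0+nf(nx)\to\psi_0$ in $H^\sigma$. The energy of these data is $nE(f)+o(n)$, while their variance and its time derivative stay bounded. By the virial identity their blow-up times tend to $0$.

4. We treat only radial perturbations; nonradial ones are expected to destroy the sphere. The proof uses that the 1d cubic soliton is reflectionless, and we make no claim for the other powers and dimensions in \cite{MRS}.
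\end{remarks}

The paper proceeds as follows. In \S\ref{S:approx} we pass to the odd function $u=r\psi$ and build a shell of radius $q$ and width $\lambda^{-1}$. The small parameter is $b=(\lambda q)^{-1}\sim(T-t)^{1/3}$, and one explicit correction to the soliton is enough.

The energy estimates of \cite{HPR,MRS} lose a large power of $T-t$, so they cannot be run toward the singularity. In \S\ref{S:darboux} we instead transform the remainder into a function $w$ that no longer feels the soliton. The algebra behind this step is known. It is the conjugation identity of Chang--Gustafson--Nakanishi--Tsai \cite[\S3.4]{CGNT}, which Martel \cite{M} used to prove asymptotic stability in 1d. See also Kaup \cite{K} for the explicit eigenfunctions and Mizumachi--Pelinovsky \cite{MP} for a nonlinear version. We normalize the transformation so that it has order zero and equals the identity near the origin.

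In \S\ref{S:comparison} we show that $w$ stays small in a critical Strichartz norm. There are three kinds of error terms.
\begin{itemize}
\item The cubic term is handled by 3d Strichartz estimates.
\item The terms localized at the shell have size $b$ and act for a rescaled time $b^{-1}$. The 1d Strichartz estimate gains a factor $b^{1/4}$ on them.
\item The variation in time of the transmission coefficient of the soliton produces a term of size $(T-t)^{-1}$ outside the sphere. This term is not integrable in time, but it affects a frequency $N$ only while $\lambda\sim N$.
\end{itemize}
Theorem \ref{T:main} is proved in \S\ref{S:proof}.

\section{Construction of an approximate solution}\label{S:approx}

For radial $\psi$, let $u$ be the odd extension of $r\psi$ to $r\in\R$. Then \eqref{E:NLS} becomes
\begin{equation}\label{E:u}
u_t-iu_{rr}=2iF(u),\qquad F(u)=r^{-2}|u|^2u .
\end{equation}
Radial Fourier multipliers on $\R^3$ correspond to even ones on $\R$, and $\|\psi\|_{\dot H^\sigma(\R^3)}^2=2\pi\|u\|^2_{\dot H^\sigma(\R)}$. We write $f\od(r)=f(r)-f(-r)$ and $\la f,g\ra=\Re\int_\R f\bar g$.

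Given parameters $p=(\theta,q,\lambda,\beta)$ with $q,\lambda>0$, set
$$
y=\lambda(r-q),\qquad b=\frac1{\lambda q},\qquad(\cT_pf)(r)=e^{i\theta+i\beta y}f(y),
$$
so that $r=q(1+by)$. We always assume that $|\beta|\le1$ and that $b$ is small. Implicit constants are absolute unless stated otherwise.

Let $\varphi=\sech y$, $\Lambda\varphi=\varphi+y\varphi'$, $D=-i\partial_y$, and
$$
L_0=1-\partial_y^2,\qquad\cQ f=4\varphi^2f+2\varphi^2\bar f,\qquad\cL=L_0-\cQ .
$$
Thus $\cL f=L_+\Re f+iL_-\Im f$, with $L_+=L_0-6\varphi^2$ and $L_-=L_0-2\varphi^2$. We have
\begin{equation}\label{E:ker}
L_-\varphi=L_+\varphi'=0,\qquad L_-(y\varphi)=-2\varphi',\qquad L_+\Lambda\varphi=-2\varphi .
\end{equation}
Put $(e_0,e_1,e_2,e_3)=(i\Lambda\varphi,\,y\varphi,\,\varphi,\,i\varphi')$. Since $\la\Lambda\varphi,\varphi\ra=1$ and $\la y\varphi,\varphi'\ra=-1$,
\begin{equation}\label{E:dual}
\text{the pairing matrix of }(i\varphi,\,-\varphi',\,\Lambda\varphi,\,-iy\varphi)\text{ with }(e_j)\text{ is the identity.}
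\end{equation}

When $p$ depends on $t$, we write $\partial_s=\lambda^{-2}\partial_t$ (at fixed $y$) and $\ell=\lambda_s/\lambda$. Define $\mu=(\mu_0,\dots,\mu_3)$ by
$$
\mu_0=\theta_s-\beta\lambda q_s+\beta^2-1,\quad\mu_1=\lambda q_s-2\beta,\quad\mu_2=\ell+4b\beta,\quad\mu_3=\beta_s+\beta\ell+\tfrac43b .
$$
The chain rule gives
\begin{equation}\label{E:conj}
\begin{gathered}
(\partial_t-i\partial_r^2)\cT_p=\lambda^2\cT_p\cA,\qquad\cA=\partial_s+iL_0+\cM,\\
\cM=iy\big(\ell(D+\beta)+\beta_s\big)-\mu_1\partial_y+i\mu_0,
\end{gathered}
\end{equation}
and
\begin{equation}\label{E:ode}
\frac{b_s}b=2b\beta-\mu_2-b\mu_1,\qquad\beta_s=4b(\beta^2-\tfrac13)+\mu_3-\beta\mu_2,\qquad\frac{(\lambda q^2)_s}{\lambda q^2}=\mu_2+2b\mu_1 .
\end{equation}

Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\zeta=1$ on $[-\frac14,\frac14]$. The approximate solution is
$$
R_p=b^{-1}\cT_pU,\qquad U=\zeta(by)(\varphi+b\Gamma),\qquad\Gamma=\tfrac13(y\varphi-y^2\varphi')+i\beta y^2\varphi .
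$$
The corresponding function on $\R^3$ is $\Psi_p(x)=R_p(|x|)/|x|$. It is supported in $q/2\le|x|\le3q/2$, and $\|\Psi_p\|_{\dot H^{1/2}}\sim b^{-1}$. The correction $\Gamma$ is the first term of the expansion in \cite{HPR}, rewritten for $u$. For a small absolute constant $b_*>0$, let
\begin{equation}\label{E:B}
\cB=\bigcup_{p:\ b<b_*,\ |\beta+1/\sqrt3|<b}\big\{\psi_0\in H^1_{\rm rad}:\ \|\psi_0-\Psi_p\|_{\dot H^{1/2}}<b^{1/10}\big\}.
\end{equation}

Throughout the paper,
$$
\eta=\tfrac1{100},\qquad\sigma_1=\tfrac12+\eta,\qquad\sigma\in\{\tfrac12,\sigma_1\}.
$$
For functions of $y$ we use the norms
\begin{gather*}
\|f\|_{Z_\pm^j}=\|\cosh(y/4)^{\pm1}f\|_{H^j}\quad(j\in\R),\qquad\|f\|_V=\|(1+b|y|)^{-\eta}f\|_{L^\infty},\\
\|f\|_{Y^\sigma}=\|e^{i\beta y}f\|_{\dot H^\sigma}+\|\la y\ra^{-\sigma}f\|_{L^2}.
\end{gather*}

\begin{proposition}\label{P:approx}
We have $(\partial_t-i\partial_r^2)R_p-2iF(R_p)=\lambda^2b^{-1}\cT_p\cE$, where
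$$
\cE=i\mu_0\varphi-\mu_1\varphi'+\mu_2\Lambda\varphi+i\mu_3y\varphi+b^2\cE_2+\cE_3 .
$$
Here $\|\cE_2\|_{Z^1_+}\lesssim1$, $\la\cE_2,e_2\ra=\la\cE_2,e_3\ra=0$, and $\|\cE_3\|_{Z^1_+}\lesssim b^3+b|\mu|$.
\end{proposition}

\begin{proof}
By \eqref{E:conj},
\begin{gather*}
\cE=(\cA-b_s/b)U-2i(1+by)^{-2}|U|^2U,\\
\cM=(\mu_2-4b\beta)y\partial_y+i(\mu_3-\tfrac43b)y-\mu_1\partial_y+i\mu_0 .
\end{gather*}
By \eqref{E:ode}, $\cE$ is affine in $\mu$. The cutoff contributes $O((1+|\mu|)e^{-c/b})$ in $Z^1_+$. The part linear in $\mu$ is the one displayed in the statement, up to $O(b|\mu|)$.

Now set $\mu=0$ and expand in $b$. The term of order $1$ vanishes because $L_0\varphi=2\varphi^3$. The coefficient of $b$ is
$$
i\cL\Gamma+4iy\varphi^3-\tfrac43iy\varphi-2\beta(\varphi+2y\varphi').
$$
It vanishes because $L_+(y\varphi-y^2\varphi')=4y\varphi-12y\varphi^3$ and $L_-(y^2\varphi)=-2(\varphi+2y\varphi')$. The coefficient of $b^2$ is
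$$
\cE_2=4i(\beta^2-\tfrac13)y^2\varphi-4\beta y\Gamma'-\tfrac43iy\Gamma-2i\big[3y^2\varphi^3-2y\varphi^2(2\Gamma+\bar\Gamma)+\varphi(2|\Gamma|^2+\Gamma^2)\big].
$$
Since $\overline{\Gamma(-y)}=-\Gamma(y)$, we get $\overline{\cE_2(-y)}=-\cE_2(y)$. So $\Re\cE_2$ is odd and $\Im\cE_2$ is even, which gives the two orthogonality relations.
\end{proof}

\begin{lemma}\label{L:norms}
\textup{(a)} If $|n|+\la y\ra|n'|\lesssim1$, then multiplication by $n$ is bounded on $Y^\sigma$. Moreover $Z_+^\sigma\subset Y^\sigma\subset Z_-^\sigma$, $Z_+^1\subset V\subset Z_-^0$, and $\||f|^2f\|_{Y^\sigma}\lesssim\|f\|_{L^\infty}^2\|f\|_{Y^\sigma}$.

\textup{(b)} We have $\|\cT_pf\|_{\dot H^\sigma}\le\lambda^{\sigma-1/2}\|f\|_{Y^\sigma}$. For odd $w\in H^1(\R)$,
\begin{equation}\label{E:hardy}
\|\cT_p^{-1}w\|_{Y^\sigma}\lesssim b^{-\eta}\lambda^{1/2-\sigma}\|w\|_{\dot H^\sigma},\qquad\|\cT_p^{-1}w\|_V\lesssim q^\eta\|w\|_{\dot C^\eta}.
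\end{equation}
\end{lemma}

\begin{proof}
(a) Use the formula $\|f\|_{\dot H^\sigma}^2=c\iint|f(y)-f(z)|^2|y-z|^{-1-2\sigma}\,dy\,dz$ and the bound
$$
\int|n(y)-n(z)|^2|y-z|^{-1-2\sigma}\,dz\lesssim\la y\ra^{-2\sigma}.
$$
This gives the statement on multipliers, and the choice $n=\sech(y/4)$ gives $Y^\sigma\subset Z^\sigma_-$. The same formula gives the cubic estimate. The other inclusions are immediate.

(b) The first bound is scaling, and the last follows from $w(0)=0$. It remains to estimate $\la y\ra^{-\sigma}\cT_p^{-1}w$ in $L^2$. Hardy's inequality on $\R^3$ gives $\||r|^{-\sigma}w\|_{L^2}\lesssim\|w\|_{\dot H^\sigma}$. This handles the region $|y|\ge2/b$, where $|y|\sim\lambda|r|$.

Let $j=1/\eta$ if $\sigma=\frac12$, and $j=\infty$ if $\sigma=\sigma_1$. By the H\"older, Sobolev and Hardy inequalities, the region $|y|\le2/b$ contributes at most a constant times
$$
b^{-1/j}\|w(q\,\cdot)\|_{L^j(-3,3)}\lesssim b^{-1/j}q^{\sigma-1/2}\|w\|_{\dot H^\sigma}=b^{-\eta}\lambda^{1/2-\sigma}\|w\|_{\dot H^\sigma}.\qedhere
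$$
\end{proof}

Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Let $\chi_0=\chi(r/q)$ and $\chi_1=\chi(4r/q)$. Viewed as functions of $y$, both satisfy the hypothesis of Lemma \ref{L:norms}(a). For odd $u\in H^1(\R)$, put
\begin{equation}\label{E:eps}
g=u-R_p\od,\qquad\epsilon=\cT_p^{-1}(\chi_1g).
\end{equation}
We fix the parameters by the usual conditions
\begin{equation}\label{E:orth}
\la\epsilon,e_j\ra=0,\qquad j=0,1,2,3 .
\end{equation}

\begin{lemma}\label{L:IFT}
Suppose that $b_0=(\lambda_0q_0)^{-1}$ and $\alpha=b_0^{1-\eta}\|u-R_{p_0}\od\|_{\dot H^{1/2}}$ are small enough, and that $|\beta_0|\le\frac34$. Then there is a locally unique $p$ satisfying \eqref{E:orth} such that
$$
z=\big(\theta-\theta_0,\ \lambda_0(q-q_0),\ \lambda/\lambda_0-1,\ \beta-\beta_0\big)=O(\alpha).
$$
Moreover $\|g\|_{\dot H^{1/2}}\lesssim\alpha/b_0$. Along an $H^1$ solution of \eqref{E:NLS}, $p$ is a $C^1$ function of $t$.
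\end{lemma}

\begin{proof}
Consider $z\mapsto(b\la\epsilon,e_j\ra)_j$ on a small fixed ball. All derivatives in $z$ can be moved onto the test functions. By \eqref{E:hardy}, the contribution of $u-R_{p_0}\od$ is therefore $O(\alpha)$ in $C^2$.

The remaining part is bounded in $C^2$ and vanishes at $z=0$. Up to sign and an error $O(b_0)$, its derivative there is the pairing matrix of
$$
i\varphi,\qquad-\varphi'-i\beta_0\varphi,\qquad\Lambda\varphi+i\beta_0y\varphi,\qquad iy\varphi
$$
with $(e_j)$. This matrix is invertible by \eqref{E:dual}, so the implicit function theorem applies. Finally, $\|R_p-R_{p_0}\|_{\dot H^{1/2}}\lesssim|z|/b_0$, and solutions are $C^1$ in time with values in $H^{-1}$.
\end{proof}

\section{Conjugation to the free flow}\label{S:darboux}

In this section $\partial=\partial_y$. Let
$$
B=\partial+\tanh y,\qquad B_-=B^2=\partial^2+2\tanh y\,\partial+1,\qquad B_+=B_-+2\varphi^2 .
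$$
Define the real-linear operators
$$
\cW=(1-\partial)^{-2}(B_+\Re+iB_-\Im),\qquad\cW^\sharp=(B_-^*\Re+iB_+^*\Im)(1+\partial)^{-2}.
$$
Put
$$
\Theta=\frac{1+\tanh y}2,\qquad a(\xi)=\Big(\frac{1+i\xi}{1-i\xi}\Big)^2 ,
$$
so that $a(D)-1=4\partial(1-\partial)^{-2}$ and $a'/a=4i/(1+\xi^2)$. Expanding the definitions, we find $\cW=I+\cK$ with
\begin{equation}\label{E:K}
\begin{gathered}
\cK=(a(D)-1)\Theta+\cK_0,\qquad\cK_0=-2i(1-\partial)^{-2}\varphi^2\Im,\\
\cW^\sharp=I-(4\Theta\partial+2\varphi^2\Re)(1+\partial)^{-2}.
\end{gathered}
\end{equation}
Since $(1-\partial)^{-1}f(y)=\int_y^\infty e^{y-z}f(z)\,dz$, the value $\cK f(y)$ depends only on the restriction of $f$ to $[y,\infty)$.

The next lemma is the cubic case of the identity in \cite{CGNT,M}, written as a first-order system in time. We include the verification.

\begin{lemma}\label{L:alg}
We have $iL_0\cW=\cW\,i\cL$. If $f\in L^2$ and $\la f,e_j\ra=0$ for all $j$, then $\cW^\sharp\cW f=f$.
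\end{lemma}

\begin{proof}
From $B^*B=L_-$, $BB^*=L_0=L_-+2\varphi^2$ and $B\varphi^2+\varphi^2B^*=0$, we get $B_+B^*=L_0B$. Multiplying on the right by $B$ and by $B^*$ gives
$$
B_+L_-=L_0B_-,\qquad B_+B_-^*=L_0^2 .
$$
With $n=\varphi^2$, we have the operator identities
\begin{gather*}
B_-L_0-L_0B_-=4n\partial^2+2n'\partial,\qquad B_-n=n\partial^2+n'\partial+n-2n^2,\\
L_0n=-n\partial^2-2n'\partial-3n+6n^2 .
\end{gather*}
Hence $B_-L_+-L_0B_+=(B_-L_0-L_0B_-)-6B_-n-2L_0n=0$. Together with $B_+L_-=L_0B_-$, this proves the first assertion.

The identity $B_+B_-^*=L_0^2$ and its adjoint give $\cW\cW^\sharp=I$. One checks that $\ker B_-$ is spanned by $\varphi,y\varphi$ and that $\ker B_+$ is spanned by $\varphi',\Lambda\varphi$. So the range of $\cW^\sharp$ is orthogonal to every $e_j$, and $\ker\cW$ is the real span of the four functions in \eqref{E:dual}. The function $f-\cW^\sharp\cW f$ lies in $\ker\cW$ and is orthogonal to every $e_j$. It vanishes by \eqref{E:dual}.
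\end{proof}

We call $c(D)$ \emph{admissible} if $c$ is a bounded rational function with poles only at $\pm i$. We call an operator \emph{localized} if it is bounded from $Z_-^j$ to $Z_+^j$ for $0\le j\le1$. By Lemma \ref{L:norms}(a), a localized operator is bounded on $Y^\sigma$.

\begin{lemma}\label{L:map}
Let $c(D)$ be admissible and $0\le j\le1$.
\begin{enumerate}
\item[(a)] The operators $c(D)$, $\cK$ and $\cW^\sharp$ are bounded on $Z^j_\pm$, $Y^\sigma$ and $V$.
\item[(b)] The operators $\cK_0$, $(1-\Theta)c(D)\Theta$ and $[c(D),\Theta]$ are localized.
\item[(c)] If $n$ is supported in $y\le-1/(2b)$ and is bounded in $C^2$, then $\|n\cK f\|_{Z_+^{j+1}}\lesssim b\|f\|_{Z_-^j}$.
\item[(d)] The operator $[\cM,\cK]+a'(D)\big(\ell(D+\beta)+\beta_s\big)\Theta$ is localized, with norm $O(b+|\mu|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $c(D)$ is a multiple of $\delta_0$ plus a function that is $O(e^{-3|y|/4})$. Hence $c(D)$ is bounded on $Y^\sigma$, on $V$, and on $e^{\kappa y}H^j$ for $|\kappa|\le\frac12$. On the last spaces it gains a derivative if $c(\infty)=0$. The spaces $Z_+^j$ and $Z_-^j$ are the intersection and the sum of the two spaces $e^{\pm y/4}H^j$. Thus (a) follows from \eqref{E:K} and Lemma \ref{L:norms}(a), and $\cK_0$ is localized.

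Multiplication by $\Theta$ maps $Z_-^j$ to $e^{y/4}H^j$, and multiplication by $1-\Theta$ maps this space to $Z_+^j$. So $(1-\Theta)c(D)\Theta$ is localized. By symmetry so is $\Theta c(D)(1-\Theta)$. The difference of these two operators is $[c(D),\Theta]$. This proves (b).

Both $\Theta$ and $\varphi^2$ map $Z_-^j$ to $e^{y/2}H^j$, so $\cK$ maps $Z_-^j$ to $e^{y/2}H^{j+1}$. On the support of $n$ we have $e^{y/2}\cosh(y/4)\le e^{-1/(8b)}$. This gives (c).

For (d), write
$$
[\cM,\cK]=[\cM,a(D)]\Theta+(a(D)-1)[\cM,\Theta]+[\cM,\cK_0].
$$
The first term is the stated one, because $[y,a(D)]=ia'(D)$. The second is localized, because $[\cM,\Theta]=(\ell y-\mu_1)\Theta'$. In the third, $\cK_0$ gains two derivatives and has decay to spare, so both $\cM\cK_0$ and $\cK_0\cM$ are localized. All coefficients of $\cM$ are $O(b+|\mu|)$.
\end{proof}

With $g$ and $\epsilon$ as in \eqref{E:eps}, we define the transformed remainder by
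\begin{equation}\label{E:w}
k=\cT_p(\chi_0\cK\epsilon),\qquad w=g+k\od,\qquad\omega=\cT_p^{-1}w .
\end{equation}
Then $w$ is odd, and $w=g=u$ for $|r|\le q/4$.

\begin{proposition}\label{P:inv}
Assume \eqref{E:orth}. For each of the spaces $H=Z_-^0,\ Z_-^\sigma,\ Y^\sigma,\ V$, we have $\|\epsilon\|_H\lesssim\|\omega\|_H$. Moreover,
\begin{gather}
\|a(D)\Theta\epsilon-\Theta\omega\|_{Z_+^\sigma}\lesssim\|\omega\|_{Z_-^\sigma},\label{E:trans}\\
\|w-g\|_{\dot H^\sigma}\lesssim b^{-\eta}\min\big(\|w\|_{\dot H^\sigma},\|g\|_{\dot H^\sigma}\big).\label{E:wg}
\end{gather}
\end{proposition}

\begin{proof}
Since $\chi_1=1$ on the support of $k$ and $\chi_1=0$ for $r\le0$,
\begin{equation}\label{E:omega}
\chi_1\omega=\epsilon+\chi_0\cK\epsilon=\cW\epsilon-(1-\chi_0)\cK\epsilon .
\end{equation}
By Lemma \ref{L:alg},
$$
\epsilon=\cW^\sharp\big(\chi_1\omega+(1-\chi_0)\cK\epsilon\big).
$$
By Lemma \ref{L:map}(c), the last term can be absorbed when $H=Z_-^j$. The cases $H=Y^\sigma$ and $H=V$ then follow from the same formula and the inclusions in Lemma \ref{L:norms}(a).

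By \eqref{E:omega} and \eqref{E:K}, $\chi_1\omega$ equals $(1-\Theta)\epsilon+a(D)\Theta\epsilon$ plus a localized operator applied to $\epsilon$. Multiply by $\Theta$. Since $\Theta(1-\chi_1)$, $\Theta(1-\Theta)$ and $(1-\Theta)a(D)\Theta$ are localized, we obtain \eqref{E:trans}.

Finally, $\|k\|_{\dot H^\sigma}\lesssim\lambda^{\sigma-1/2}\|\epsilon\|_{Y^\sigma}$. The norm $\|\epsilon\|_{Y^\sigma}$ is controlled both by $\|\omega\|_{Y^\sigma}$ and by $\|\cT_p^{-1}g\|_{Y^\sigma}$. So \eqref{E:wg} follows from \eqref{E:hardy}.
\end{proof}

\section{Comparison to the exact solution}\label{S:comparison}

Let $I=[0,t_1]$. For odd functions on $I\times\R$, define
$$
\|w\|_X=\|w\|_{L^\infty_tL^2(\R)}+\|w\|_{L^4_tL^\infty(\R)}+\|w/r\|_{L^4_tL^3(\R^3)},
$$
and let $X'$ be the sum of the spaces $L^1_tL^2(\R)$, $L^{4/3}_tL^1(\R)$ and $r\,L^{4/3}_tL^{3/2}(\R^3)$. The pair $(4,\infty)$ is Schr\"odinger admissible in dimension one, and $(4,3)$ is admissible in dimension three. On odd functions the two free flows coincide. The homogeneous Strichartz estimates \cite{Caz}, their duals and the Christ--Kiselev lemma \cite{CK} therefore give
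\begin{equation}\label{E:Str}
\|w\|_X\lesssim\|w(0)\|_{L^2}+\|w_t-iw_{rr}\|_{X'} .
\end{equation}
With even Littlewood--Paley projections $P_N$, $N\in2^{\mathbb Z}$, set
$$
\|w\|_{X^\sigma}^2=\sum_NN^{2\sigma}\|P_Nw\|_X^2 .
$$

Throughout this section, $\psi\in C(I;H^1)$ is a radial solution, $p(t)$ is a $C^1$ path satisfying \eqref{E:orth}, and $b_0>0$ is small. We assume that on $I$
\begin{equation}\label{E:boot}
b\le2b_0,\qquad|\lambda q^2-1|\le\tfrac12,\qquad|\beta+\tfrac1{\sqrt3}|\le b^{1/2},\qquad\|w\|_{X^{1/2}}\le b_0^{1/20}.
\end{equation}
In particular, $q\sim b$ and $\lambda\sim b^{-2}$.

The norms $\|w\|_{X^\sigma}$ are finite a priori. Indeed, the $H^1$ local theory gives $|\psi|^2\psi\in L^1(I;H^1)$, so $\|P_Nu\|_X\le C\la N\ra^{-1}$ by \eqref{E:Str}. The functions $R_p$ and $k$ are bounded in $H^2$ on $I$, so Bernstein's inequality gives the same bound for $w$. By dominated convergence, $\|w\|_{X^\sigma}$ depends continuously on $t_1$, and its limit as $t_1\to0$ is comparable to $\|w(0)\|_{\dot H^\sigma}$.

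We write $\cT=\cT_p$ and
$$
\nu(t)=\|\omega(t)\|_{Z_-^{1/2}},\qquad\rho(t)=1+\|\omega(t)\|_V .
$$
By \eqref{E:hardy} and \eqref{E:boot}, $\nu\lesssim b^{-\eta}$.

By \eqref{E:u} and Proposition \ref{P:approx},
\begin{equation}\label{E:g}
g_t-ig_{rr}=2iF(g)+\lambda^2\big(\cT(f_1+i\cQ\epsilon)\big)\od,
\end{equation}
where
$$
f_1=-b^{-1}\cE+\frac{2i}{(1+by)^2}\big(2|U|^2\epsilon+U^2\bar\epsilon+2bU|\epsilon|^2+b\bar U\epsilon^2\big)-i\cQ\epsilon .
$$
Thus $f_1+b^{-1}\cE$ is a sum of terms that are linear or quadratic in $\epsilon,\bar\epsilon$. Their coefficients, and the first derivatives of these, are $O(b\sech^3(y/4))$. Multiplying \eqref{E:g} by $\chi_1$, we get
\begin{equation}\label{E:epseq}
\epsilon_s+i\cL\epsilon+\cM\epsilon=f_1+f_2+f_3,
\end{equation}
with
$$
f_2=\frac{2ib^2|\epsilon|^2\epsilon}{(1+by)^2},\qquad f_3=[\cA,\chi_1]\omega+\frac{2ib^2(\chi_1-\chi_1^3)|\omega|^2\omega}{(1+by)^2}.
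$$
Here we used that $g=w$ on the interval $q/16\le r\le q/8$, which contains the support of $f_3$. For $j=0,1$, \eqref{E:conj} shows that $[\cA,\chi_j]$ is a first-order differential operator supported where $\chi_j'\neq0$. Its coefficients and their derivatives are $O(b+b|\mu_1|)$.

\begin{proposition}\label{P:mod}
On $I$,
\begin{equation}\label{E:mod}
|\mu|\lesssim b^2(1+\nu^2),\qquad|\mu_2|+|\mu_3|\lesssim b^3+b^2(\nu+\nu^2).
\end{equation}
\end{proposition}

\begin{proof}
Pair \eqref{E:epseq} with $e_j$. By \eqref{E:orth} and \eqref{E:ker}, $\la\epsilon_s,e_j\ra=\la i\cL\epsilon,e_j\ra=0$. For the other terms we move derivatives onto $e_j$, and use Proposition \ref{P:inv} and the embedding $H^{1/2}\subset L^3$. Since $b\nu\le1$, this gives
$$
|\la\cE,e_j\ra|\lesssim b(b+|\mu|)\nu+b^2\nu^2+b^3\nu^3\lesssim b^2(\nu+\nu^2)+b\nu|\mu| .
$$
By Proposition \ref{P:approx} and \eqref{E:dual},
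$$
|\mu_j|\le|\la\cE,e_j\ra|+b^2|\la\cE_2,e_j\ra|+C(b^3+b|\mu|).
$$
Since $b+b\nu$ is small, the first estimate follows. For $j=2,3$ the term with $\cE_2$ vanishes, which gives the second.
\end{proof}

In particular $|\mu|\lesssim b^{2-2\eta}$. By \eqref{E:ode} and \eqref{E:boot},
\begin{equation}\label{E:rates}
-\frac{\dot b}b\sim\frac{\dot\lambda}\lambda\sim b^{-3},\qquad|\ell|\lesssim b,\qquad|\beta_s|\lesssim b^{3/2}.
\end{equation}

\begin{proposition}\label{P:weq}
The function $w$ satisfies
\begin{equation}\label{E:weq}
w_t-iw_{rr}=\big(\Theta(y)A(t,-i\partial_r)w\big)\od+2iF(w)+\lambda^2\big(\cT(f_{\rm loc}+f_{\rm far})\big)\od,
\end{equation}
where
$$
A(t,\xi)=-4i\,\frac{\dot\lambda}\lambda\,\frac{\xi/\lambda}{1+(\xi/\lambda-\beta)^2},
$$
and
\begin{equation}\label{E:f}
\|f_{\rm loc}\|_{Z_+^\sigma}\lesssim b^{1-2\eta}+b\rho\|\omega\|_{Y^\sigma},\qquad\|f_{\rm far}\|_{Y^\sigma}\lesssim(b^{3/2}+b^2\rho^2)\|\omega\|_{Y^\sigma}.
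\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{L:alg} says that $iL_0\cK=\cK\,i\cL-i\cQ$. So by \eqref{E:epseq},
$$
\cA\cK\epsilon=\cK(f_1+f_2+f_3)-i\cQ\epsilon+[\cM,\cK]\epsilon .
$$
We have $\chi_0\cK f_3=0$, because $f_3$ is supported to the left of the support of $\chi_0$. We now add the equation for $k\od$ to \eqref{E:g}. The potential $\cQ$ cancels where $\chi_0=1$, and we obtain
$$
w_t-iw_{rr}=2iF(g)+\lambda^2\big(\cT(f_4+\chi_0[\cM,\cK]\epsilon+\chi_0\cK f_2)\big)\od,
$$
where
$$
f_4=f_1+\chi_0\cK f_1+i(1-\chi_0)\cQ\epsilon+[\cA,\chi_0]\cK\epsilon .
$$

By Propositions \ref{P:approx} and \ref{P:mod}, $\|b^{-1}\cE\|_{Z_+^1}\lesssim b^{1-2\eta}$. The other terms of $f_1$ are bounded in $Z_+^\sigma$ by $Cb(1+\|\epsilon\|_V)\|\epsilon\|_{Z_-^\sigma}$, by the product rule in $H^\sigma\cap L^\infty$. The last two terms of $f_4$ are bounded by $Cb\|\epsilon\|_{Z_-^\sigma}$; for the last one we use Lemma \ref{L:map}(c). By Proposition \ref{P:inv}, $f_4$ obeys the first bound in \eqref{E:f}.

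Next, let
$$
c_t(\xi)=\frac{4i\big(\ell(\xi+\beta)+\beta_s\big)}{1+\xi^2}.
$$
This is a combination of two fixed admissible symbols with coefficients $O(b)$. Write $\approx$ for equality up to an error $O(b\|\omega\|_{Z_-^\sigma})$ in $Z_+^\sigma$. By Lemma \ref{L:map}(d), \eqref{E:trans} and Lemma \ref{L:map}(b), in this order,
$$
[\cM,\cK]\epsilon\approx-c_t(D)a(D)\Theta\epsilon\approx-c_t(D)\Theta\omega\approx-\Theta c_t(D)\omega .
$$
Since $(1-\chi_0)\Theta$ is localized, also $\chi_0[\cM,\cK]\epsilon\approx-\Theta c_t(D)\omega$. Let $f_{\rm loc}$ be the sum of $f_4$ and the error in this relation. We have $\cT(D+\beta)=-i\lambda^{-1}\partial_r\cT$ and $\lambda^2\ell=\dot\lambda/\lambda$. So the part of $c_t$ that contains $\ell$ gives the first term of \eqref{E:weq}.

Finally, $g=w$ for $|r|\le q/4$, and $\chi_1=1$ for $r\ge q/8$. Hence
$$
2iF(g)-2iF(w)=\lambda^2\big(\cT(f_2-\tilde f_2)\big)\od,
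$$
where $\tilde f_2$ is $f_2$ with $\epsilon$ replaced by $\chi_1\omega$. Thus \eqref{E:weq} holds with
$$
f_{\rm far}=f_2-\tilde f_2+\chi_0\cK f_2-4i\beta_s\Theta(1+D^2)^{-1}\omega .
$$
We can write $f_2=2ib^2|n\epsilon|^2n\epsilon$ with $n=\chi(16r/q)(1+by)^{-2/3}$. This $n$ satisfies the hypothesis of Lemma \ref{L:norms}(a), and $\|n\epsilon\|_{L^\infty}\lesssim\|\epsilon\|_V$. So $\|f_2\|_{Y^\sigma}\lesssim b^2\rho^2\|\omega\|_{Y^\sigma}$, and the same holds for $\tilde f_2$. The second bound in \eqref{E:f} now follows from Lemma \ref{L:map}(a) and \eqref{E:rates}.
\end{proof}

\begin{proposition}\label{P:main}
Assume \eqref{E:boot} with $b_0$ small enough. Then for $\sigma\in\{\frac12,\sigma_1\}$,
$$
\|w\|_{X^\sigma}\lesssim\|w(0)\|_{\dot H^\sigma}+b_0^{1/5},
$$
with a constant independent of $t_1$.
\end{proposition}

\begin{proof}
We use the measure $d\varsigma=b^{-3}dt$ on $I$. By \eqref{E:rates}, $d\varsigma\sim|db|/b$. Hence
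\begin{equation}\label{E:meas}
\|b^\kappa\|_{L^j(d\varsigma)}\lesssim_\kappa b_0^\kappa\qquad(\kappa>0,\ 1\le j\le\infty).
\end{equation}
Interpolating between $L^4_tL^\infty$ and $L^\infty_tL^\infty$, and using Bernstein's inequality, we get
$$
N^\eta\|P_Nw\|_{L^{2/\eta}_tL^\infty}\lesssim N^{1/2}\|P_Nw\|_X .
$$
So $\|w\|_{L^{2/\eta}_t\dot C^\eta}\lesssim1$. Equivalently, $b^{3\eta/2}\|w\|_{\dot C^\eta}$ is bounded in $L^{2/\eta}(d\varsigma)$. Since $\rho\lesssim1+b^\eta\|w\|_{\dot C^\eta}$, H\"older's inequality and \eqref{E:meas} give
\begin{equation}\label{E:rho}
\|b^\eta\rho\|_{L^j(d\varsigma)}\lesssim1\qquad(1\le j\le2).
\end{equation}

\smallskip\noindent\emph{Step 1. The diagonal term.}
Write $A=A(t,-i\partial_r)$. Applying $P_N$ to \eqref{E:weq} gives
$$
(\partial_t-i\partial_r^2)P_Nw=(\Theta AP_Nw)\od+G_N,
$$
where
$$
G_N=\big([P_N,\Theta]Aw\big)\od+2iP_NF(w)+\lambda^2P_N\big(\cT(f_{\rm loc}+f_{\rm far})\big)\od .
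$$
We have $|A(t,\xi)|\lesssim(\dot\lambda/\lambda)\min(|\xi|/\lambda,\lambda/|\xi|)$. Since $\lambda$ is increasing,
$$
\int_I\frac{\dot\lambda}\lambda\min\Big(\frac N\lambda,\frac\lambda N\Big)\,dt\le2
$$
for every $N$. We place $(\Theta AP_Nw)\od$ in $L^1_tL^2$, apply \eqref{E:Str} on subintervals $[0,t]$, and use Gronwall's inequality. This gives $\|P_Nw\|_X\lesssim\|P_Nw(0)\|_{L^2}+\|G_N\|_{X'}$, uniformly in $N$. Therefore
\begin{equation}\label{E:lin}
\|w\|_{X^\sigma}\lesssim\|w(0)\|_{\dot H^\sigma}+\Big(\sum_NN^{2\sigma}\|G_N\|_{X'}^2\Big)^{1/2}.
\end{equation}
The time exponents in $X'$ are less than $2$. By Minkowski's inequality we may thus sum in $N$ before integrating in $t$.

\smallskip\noindent\emph{Step 2. The commutator.}
The bound on $A$ gives $\|Aw\|_{L^2}\lesssim b^{-3}\lambda^{-\sigma}\|w\|_{\dot H^\sigma}$. For $N\le b\lambda$ we use $\|[P_N,\Theta]\|_{L^2\to L^2}\lesssim1$. The weighted $\ell^2$ sum over these $N$ is $O(b^{\sigma-3}\|w\|_{\dot H^\sigma})$. Its $L^1_t$ norm is $O(b_0^{1/2}\|w\|_{X^\sigma})$.

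For $N>b\lambda$, let $K_N$ be the kernel of $P_N$. As functions of $r$, $\Theta$ and its translate by $z$ differ in $L^2$ by $O(\min(|z|^{1/2},\lambda^{1/2}|z|))$. By the Cauchy--Schwarz inequality,
$$
\|[P_N,\Theta]\|_{L^2\to L^1}\lesssim\int|K_N(z)|\min(|z|^{1/2},\lambda^{1/2}|z|)\,dz\lesssim\min(N^{-1/2},\lambda^{1/2}N^{-1}).
$$
The weighted $\ell^2$ sum over these $N$ is therefore at most a constant times
$$
\lambda^{\sigma-1/2}|\log b|^{1/2}\,b^{-3}\lambda^{-\sigma}\|w\|_{\dot H^\sigma}\sim b^{-2}|\log b|^{1/2}\|w\|_{\dot H^\sigma}.
$$
Since $\|f\|_{L^{4/3}(dt)}=\|b^{9/4}f\|_{L^{4/3}(d\varsigma)}$, its $L^{4/3}_t$ norm is $O(b_0^{1/5}\|w\|_{X^\sigma})$.

\smallskip\noindent\emph{Step 3. The localized terms.}
For $N\le1$ we have $\|P_Nf\|_{L^1}\lesssim\|f\|_{L^1}$, and for $N\ge1$ we have
$$
\|P_Nf\|_{L^1}\lesssim\|P_Nf\|_{L^2}+\|P_N(yf)\|_{L^2}+N^{-1}\|f\|_{L^2}.
$$
Hence $Z_+^\sigma\subset\dot B^\sigma_{1,2}$. By scaling,
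$$
\|\lambda^2\cT f_{\rm loc}\|_{\dot B^\sigma_{1,2}}\lesssim\lambda^{1+\sigma}\|f_{\rm loc}\|_{Z_+^\sigma}\sim b^{-3}\lambda^{\sigma-1/2}\|f_{\rm loc}\|_{Z_+^\sigma}.
$$
We use \eqref{E:f}, \eqref{E:hardy} and $\lambda^{\sigma-1/2}\lesssim b^{-2\eta}$, followed by \eqref{E:meas} and \eqref{E:rho}. The $L^{4/3}_t$ norm of this expression is bounded by a constant times
$$
\big\|b^{1/4-4\eta}+b^{1/4-\eta}\rho\,\|w\|_{\dot H^\sigma}\big\|_{L^{4/3}(d\varsigma)}\lesssim b_0^{1/5}\big(1+\|w\|_{X^\sigma}\big).
$$

\smallskip\noindent\emph{Step 4. The remaining terms.}
By Lemma \ref{L:norms}(b), \eqref{E:f} and \eqref{E:rho},
$$
\|\lambda^2\cT f_{\rm far}\|_{L^1_t\dot H^\sigma}\lesssim\big\|b^{1/2-\eta}+b^{1-\eta}\rho^2\big\|_{L^1(d\varsigma)}\|w\|_{X^\sigma}\lesssim b_0^{1/5}\|w\|_{X^\sigma}.
$$
Let $v=w/r$, viewed as a function on $\R^3$, so that $F(w)/r=|v|^2v$. The characterization of Besov norms by differences gives
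$$
\||v|^2v\|_{\dot B^\sigma_{3/2,2}}\lesssim\|v\|_{L^6}^2\|v\|_{\dot B^\sigma_{3,2}} .
$$
Also $\dot B^{1/2}_{3,2}(\R^3)\subset L^6$, and $\|v\|_{L^4_t\dot B^\sigma_{3,2}}\lesssim\|w\|_{X^\sigma}$ by Minkowski's inequality. So $F(w)$ contributes $O(\|w\|_{X^{1/2}}^2\|w\|_{X^\sigma})$ to \eqref{E:lin}.

Collecting these bounds and using \eqref{E:boot}, we obtain
$$
\|w\|_{X^\sigma}\lesssim\|w(0)\|_{\dot H^\sigma}+b_0^{1/5}+b_0^{1/10}\|w\|_{X^\sigma}.
$$
The last term is finite and can be absorbed.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Let $\cO$ be the set of radial $H^1$ data whose maximal solution belongs to $\cB$ at some time. It is nonempty and invariant under the flow. To prove (i), we may assume that $\psi_0$ lies in the ball of \eqref{E:B} centered at $\Psi_{p_0}$. By scaling we may also assume that $\lambda_0q_0^2=1$. Let $b_0=(\lambda_0q_0)^{-1}$ and $\tilde\beta=\beta+1/\sqrt3$.

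\smallskip\noindent\emph{Step 1. The bootstrap.}
Lemma \ref{L:IFT} and \eqref{E:wg} provide $p(0)$ such that, at $t=0$,
$$
b=b_0(1+O(b_0)),\qquad\lambda q^2=1+O(b_0),\qquad|\tilde\beta|\le2b_0,\qquad\|w\|_{\dot H^{1/2}}\lesssim b_0^{2/25}.
$$
So \eqref{E:boot} holds on a short interval. Let $t^*\le T$ be the supremum of the times $t_1$ such that $p$ can be continued to $[0,t_1]$ with \eqref{E:orth} and \eqref{E:boot}.

On $[0,t^*)$ the function $b$ is decreasing, and we use it as the independent variable. By \eqref{E:ode} and \eqref{E:mod},
\begin{equation}\label{E:bode}
\begin{aligned}
b\frac d{db}\log(\lambda q^2)&=O(b^2+b\nu+b\nu^2),\\
b\frac{d\tilde\beta}{db}&=4\tilde\beta+O(\tilde\beta^2+b^2+b\nu+b\nu^2).
\end{aligned}
\end{equation}
Both error terms are $O(b^{1-2\eta})$. We integrate from $b(0)$ down to $b$, using the factor $b^{-4}$ in the second equation. With Proposition \ref{P:main}, this gives
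$$
|\lambda q^2-1|\lesssim b_0^{1-2\eta},\qquad|\tilde\beta|\lesssim b^{1-2\eta},\qquad\|w\|_{X^{1/2}}\lesssim b_0^{2/25}.
$$
If $b_*$ is small, every inequality in \eqref{E:boot} is thus strictly improved.

By \eqref{E:wg}, $\|g\|_{\dot H^{1/2}}\lesssim b^{-\eta}$, so
\begin{equation}\label{E:crit}
\|\psi(t)\|_{\dot H^{1/2}}\sim b^{-1}.
\end{equation}
Suppose that $t^*<T$. Then $b$ is bounded below on $[0,t^*)$. Hence $\dot p$ is bounded and $p$ has a limit at $t^*$. Lemma \ref{L:IFT} continues $p$ beyond $t^*$, and \eqref{E:boot} persists by continuity. This is a contradiction, so $t^*=T$. By \eqref{E:rates}, $-\dot b\sim b^{-2}$, and therefore $T<\infty$.

\smallskip\noindent\emph{Step 2. The gradient.}
In Steps 2--4, constants may depend on the solution. Since $w(0)\in H^1$, Proposition \ref{P:main} gives
\begin{equation}\label{E:sub}
\sup_{t<T}\|w(t)\|_{\dot H^{\sigma_1}}<\infty .
\end{equation}
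Let $\tilde h=\psi-\Psi_p=g/r$. By \eqref{E:wg}, $\|\tilde h\|_{\dot H^{\sigma_1}}\lesssim b^{-\eta}$. We use the embedding $\dot H^{3/4}\subset L^4$, interpolation and Young's inequality. For every $\delta>0$,
$$
\|\tilde h\|_{L^4}^4\lesssim\|\tilde h\|_{\dot H^{\sigma_1}}^{100/49}\|\nabla\tilde h\|_{L^2}^{96/49}\le\delta\|\nabla\tilde h\|_{L^2}^2+C_\delta b^{-1}.
$$
Also,
$$
\Big|\int\nabla\Psi_p\cdot\nabla\overline{\tilde h}\,dx\Big|\lesssim\|\Psi_p\|_{\dot H^{2-\sigma_1}}\|\tilde h\|_{\dot H^{\sigma_1}}\lesssim\lambda^{3/2}.
$$
A direct computation gives $\|\Psi_p\|_{L^4}^4\sim\lambda^2$ and
$$
E(\Psi_p)=4\pi q^2\lambda^3\big(2\beta^2-\tfrac23+O(b)\big)=O(\lambda^{7/4}).
$$
We insert these bounds and $\|\psi\|_{L^4}^4\le(1+\delta)\|\Psi_p\|_{L^4}^4+C_\delta\|\tilde h\|_{L^4}^4$ into the identity $E(\psi)=E(\psi_0)$. It follows that, for every $\delta>0$,
\begin{equation}\label{E:grad}
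\|\nabla\tilde h\|_{L^2}^2\le\delta\lambda^2+C_\delta\lambda^{7/4}.
\end{equation}
In particular $\|\nabla\psi\|_{L^2}\lesssim\lambda$. Since $T<\infty$, this forces $\lambda\to\infty$ and $b\to0$ as $t\to T$. Integrating $-\dot b\sim b^{-2}$, we find
\begin{equation}\label{E:T}
T-t\sim b^3 ,
\end{equation}
with absolute constants.

\smallskip\noindent\emph{Step 3. The parameters.}
By \eqref{E:sub} and \eqref{E:hardy}, $\nu\lesssim\|\omega\|_{Y^{\sigma_1}}\lesssim b^{-\eta}\lambda^{-\eta}\sim b^\eta$. So the errors in \eqref{E:bode} are $O(b^{1+\eta})$, and $|\mu|\lesssim b^2$. Hence there is $m>0$ such that
$$
\lambda q^2=m+O(b^{1+\eta}),\qquad\tilde\beta=O(b^{1+\eta}).
$$
Then $\dot q=\lambda(2\beta+\mu_1)=-\frac2{\sqrt3}mq^{-2}(1+O(b^{1+\eta}))$. Integrating from $T$, with $q_m$ and $\lambda_m$ evaluated at $\tau=T-t$, we get
$$
q/q_m=1+O(b^{1+\eta}),\qquad\lambda/\lambda_m=1+O(b^{1+\eta}).
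$$
In particular $\lambda(q-q_m)=O(b^\eta)$ and $b^{-1}=\lambda_mq_m+O(b^\eta)$. Moreover,
$$
\theta_s=1+\beta^2+\beta\mu_1+\mu_0=\tfrac43+O(b^{1+\eta}),\qquad(b^{-1})_s=\tfrac2{\sqrt3}+O(b^{1+\eta}).
$$
Since $\lambda^2dt\sim b^{-2}|db|$, there is $\gamma\in\R$ such that $\theta=\gamma+\frac2{\sqrt3}\lambda_mq_m+O(b^\eta)$. Comparing $\Psi_p=\lambda(1+by)^{-1}\cT_pU$ with \eqref{E:S}, we conclude that
\begin{equation}\label{E:close}
\|\Psi_p-e^{i\gamma}S_m\|_{L^2}+\lambda^{-1}\|\nabla(\Psi_p-e^{i\gamma}S_m)\|_{L^2}\lesssim b^\eta .
\end{equation}
With \eqref{E:grad}, this proves the assertion on $\nabla h$ in \eqref{E:h}.

\smallskip\noindent\emph{Step 4. The limit of the remainder.}
Fix $\varrho>0$. Let $\phi$ be a smooth radial function that vanishes near $0$ and equals $1$ for $|x|\ge\varrho$. The radial Sobolev inequality gives $\|\psi\|_{L^\infty(\operatorname{supp}\phi)}^2\lesssim_\phi\|\psi\|_{L^2}\|\nabla\psi\|_{L^2}$. Hence
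$$
\|(i\partial_t+\Delta)(\phi\psi)\|_{L^2}\lesssim_\phi1+\|\nabla\psi\|_{L^2}\lesssim(T-t)^{-2/3}.
$$
This is integrable in time. So $\psi(t)$, and hence $\tilde h(t)$, converges in $L^2(|x|\ge\varrho)$.

Near the origin we use \eqref{E:sub}, the embedding $\dot H^{\sigma_1}(\R)\subset\dot C^\eta$, \eqref{E:hardy} and the bound $\|\epsilon\|_V\lesssim\|\omega\|_V$. Together with $g=w$ on $|r|\le q/4$, they give $|g(r)|\lesssim(q+|r|)^\eta$. Thus
$$
\limsup_{t\to T}\|\tilde h(t)\|_{L^2(|x|\le\varrho)}\lesssim\varrho^{1/2}.
$$
Therefore $\tilde h(t)$ converges in $L^2(\R^3)$ to some $\psi^*$. By \eqref{E:close}, so does $h(t)$.

To obtain the regularity of $\psi^*$, we apply $\cT$ to \eqref{E:trans} and get
$$
\big\|a(-i\lambda^{-1}\partial_r-\beta)(\Theta\chi_1g)-\Theta w\big\|_{L^2(dr)}\lesssim\lambda^{-1/2}\nu\to0 .
$$
The function $\Theta\chi_1g$ tends to $1_{r>0}\,r\psi^*$ in $L^2$. The multiplier tends strongly to the constant $a(1/\sqrt3)=e^{2\pi i/3}$. Since $w$ is odd and $|w|\lesssim|r|^\eta$, it follows that $w(t)\to e^{2\pi i/3}r\psi^*$ in $L^2_{\rm loc}(\R)$. By \eqref{E:sub}, $\psi^*\in H^{\sigma_1}(\R^3)$. This completes the proof of (i).

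\smallskip\noindent\emph{Step 5. Openness and the blow-up time.}
We use the standard critical stability theory and persistence of regularity; see \cite{CW} and \cite[\S2]{KM}, where the sign of the nonlinearity plays no role. Let $\psi$ be an $H^1$ solution on a compact interval $J\ni0$, and let $\psi_{0,n}\in H^1$ tend to $\psi(0)$ in $\dot H^{1/2}$. Then for large $n$ the $H^1$ solutions $\psi_n$ exist on $J$, and $\psi_n\to\psi$ in $C(J;\dot H^{1/2})$. Since $\cB$ is open for the $\dot H^{1/2}$ norm, so is $\cO$.

For (iii), we may assume after a time translation that $\psi_0$ and $\psi_{0,n}$ lie in the same ball of \eqref{E:B}. Fix $0<t<T$. For large $n$ we have $T_n>t$, and \eqref{E:crit} and \eqref{E:T} give
$$
T_n-t\sim\|\psi_n(t)\|_{\dot H^{1/2}}^{-3}\sim\|\psi(t)\|_{\dot H^{1/2}}^{-3}\sim T-t,
$$
with absolute constants. Letting $t\to T$, we obtain $T_n\to T$.

\smallskip\noindent\emph{Step 6. The solutions of \cite{HPR}.}
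We recall what is proved in \cite[Proposition 2.1 and \S4]{HPR}. For a fixed large $N$ and small $t>0$, these solutions satisfy
$$
\|\psi-\psi^{(N)}\|_{L^2}+t^{2/3}\|\nabla(\psi-\psi^{(N)})\|_{L^2}\le t^{2N/3},\qquad\psi^{(N)}=e^{i\vartheta+i\dot qr/2}\lambda\,U^{(N)}(y,t).
$$
Here $t^{-1/3}q$ and $(\lambda q^2)^{-1}$ are polynomials in $t^{2/3}$, with constant terms $12^{1/6}$ and $1$. The profile $U^{(N)}$ is a smooth truncation, at $|y|\sim b^{-1}$, of
$$
\varphi+b\Big(-\tfrac13(y^2\varphi)'+\tfrac i{\sqrt3}y^2\varphi+c\varphi'+ic'\varphi\Big)+O(b^2).
$$
The constants $c,c'$ are real, and the error decays exponentially together with its derivatives.

Put $\beta=-\dot q/(2\lambda)=-1/\sqrt3+O(b^2)$. Our profile satisfies
$$
\frac U{1+by}=\varphi+b\big(-\tfrac13(y^2\varphi)'+i\beta y^2\varphi\big)+O(b^2)\qquad\text{in }Z^1_+ .
$$
The terms with $c$ and $c'$ are removed by shifting $q$ by $O(b/\lambda)$ and the phase by $O(b)$. An error $O(b^2)$ in the profile has size $O(b)$ in $\dot H^{1/2}(\R^3)$. So for small $t$ there is $p$ with $b\sim t^{1/3}$, $|\beta+1/\sqrt3|<b$, and
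$$
\|\overline{\psi(t)}-\Psi_p\|_{\dot H^{1/2}}\lesssim b+t^{(2N-1)/3}\lesssim b .
$$
Hence $\overline{\psi(t)}\in\cB$ for small $t$. Since $\overline{\psi(-t)}$ solves \eqref{E:NLS}, assertion (ii) follows. \qed

\end{document}
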